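# The generic Torelli theorem for hypersurfaces: the remaining cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general hypersurface of degree $d\ge3$ in $\mathbb P^{N-1}$, with $d\mid N$, is determined by its rational Hodge structure, unless it is a plane cubic, a quartic surface or a cubic fourfold. This was known only for quintic threefolds and for sufficiently large $d$. It completes the generic Torelli theorem for hypersurfaces. We prove the stronger fact that a general form is determined by the tensor that its associated form induces on the normal space to its orbit.

## 1. Introduction

Let $S=\mathbb C[x_1,\dots,x_N]$, let $d\ge 3$, and let $B\subset S^d$ be the set of forms $f$ that define smooth hypersurfaces $X_f\subset\mathbb P^{N-1}$. The generic Torelli problem asks whether a very general $X_f$ is determined by the Hodge structure $H^{N-2}_{\rm prim}(X_f,\mathbb Q)$.

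### Previous results

Building on Carlson–Griffiths [CaG], Donagi [D] answered this positively for $N\ge4$ and $d\nmid N$, apart from cubic surfaces and two series of degrees 6 and 4. Cox–Green [CoG] settled the sextic series. The quartic series was settled by Voisin [V3] in large dimension and by Lin–Zhang [LZ] in all dimensions.

The case $d\mid N$, which contains the Calabi–Yau hypersurfaces, is out of reach of Donagi's method. Voisin proved it for quintic threefolds [V2] and for sufficiently large $d$ [V3, Theorem 0.7]. This leaves all small degrees open, each in infinitely many dimensions. For $N>d$ the problem is posed as Question 1.6 in [LZ], where quartic sixfolds and cubic sevenfolds are listed as open cases.

Voisin also expects that, for general $f$, the infinitesimal variation of Hodge structure has a unique "polynomial structure" [V3, §1.2]. For $d\mid N$ this was known only for the quintic threefold.

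### New results

Throughout we assume
$$d\ge3,\qquad d\mid N,\qquad (d,N)\ne(3,3),(4,4),(3,6).$$
Then $\sigma:=N(d-2)$ equals $md$ with $m\ge3$.

The Jacobian ring $R_f=S/J_f$ is a complete intersection with socle degree $\sigma$. The *associated form* of $f$ is a linear functional $\mathbf f$ on $S^\sigma$ with kernel $J_f^\sigma$. The space $J_f^d$ is the tangent space to the orbit $\mathrm{GL}_N\cdot f$. So $\mathbf f$ induces a form of degree $m$ on the normal space to the orbit:
$$\mathbf y_f(h)=\mathbf f(h^m),\qquad h\in R_f^d .$$
For $N=d$ this is the Yukawa coupling.

**Theorem A.** There is a Zariski open set $U\subset B$, containing the Fermat form, with the following property. Let $f\in U$ and $g\in B$, and let $\varphi:R_g^d\to R_f^d$ be a linear isomorphism such that $\mathbf y_f\circ\varphi$ is proportional to $\mathbf y_g$. Then $\varphi$ is induced by a linear change of variables, and $f$ and $g$ are linearly equivalent.

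The three excluded pairs have $m\le2$, and Theorem A is false for them.

**Theorem B.** Let $f\in B$ be very general and $g\in B$ arbitrary. If $H^{N-2}_{\rm prim}(X_f,\mathbb Q)\cong H^{N-2}_{\rm prim}(X_g,\mathbb Q)$ as Hodge structures, then $X_f$ and $X_g$ are projectively equivalent. For isomorphisms of polarized integral Hodge structures, this holds for all $f$ in a dense Zariski open set.

The case $d\nmid N$ is [LZ, Theorem 1.2], and integral Torelli theorems are known for quartic surfaces [PS] and cubic fourfolds [V1]. Hence:

**Corollary C.** The generic Torelli theorem for polarized integral Hodge structures holds for hypersurfaces of every degree $\ge3$ and every dimension $\ge2$, except cubic surfaces.

Lin and Zhang prove that, for $d<N$, the statement of Theorem B implies categorical Torelli for *all* smooth hypersurfaces of that degree and dimension (see [LZ, after Question 1.6]). Their reduction gives:

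**Corollary D.** If $d<N$, two smooth hypersurfaces of degree $d$ in $\mathbb P^{N-1}$ with Fourier–Mukai equivalent Kuznetsov components are projectively equivalent.

With the results of [LZ] for $d\nmid N$, this leaves cubic fourfolds as the only exception to categorical Torelli in the range $3\le d<N$.

### Method

Alper, Isaev and Kruzhilin [AIK, §3] study the case $m=1$, that of binary quartics and ternary cubics. They identify the associated form with the conormal vector of the orbit. They also observe that the Fermat form has finite stabilizer, while its associated form is stabilized by a torus.

We use this torus for $m\ge3$. We encode the polynomial structures compatible with $\mathbf y_f$ as points of a projective variety, in which the standard structure is isolated. At the Fermat form the torus acts on this variety, so Borel's fixed point theorem reduces uniqueness to a problem about monomials.

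Lemmas 1 and 3 are versions of Donagi's symmetrizer argument [D]. Condition (A2) below, for a single linear form, was used by Voisin [V3, §1.2] to prove local rigidity of polynomial structures.

## 2. Reduction to monomials

Write $R=R_f$, $r_k=\dim R^k$, and
$$w=r_{d-1}=\binom{N+d-2}{d-1}-N .$$
The pairings $R^k\times R^{\sigma-k}\to R^\sigma$ are perfect. So no nonzero element of $R^k$ annihilates $R^j$ if $j+k\le\sigma$.

Put $x=(x_1,\dots,x_N)$. The Koszul complex $(\Lambda^\bullet\mathbb C^N\otimes R,\ x\wedge)$ has $i$-th cohomology $\mathrm{Tor}^S_{N-i}(R,\mathbb C)$. It is therefore exact at $\Lambda^i\mathbb C^N\otimes R^k$ unless $k=(N-i)(d-2)$. In particular, it is exact for $i\le2$ and $k\le d+3$.

**Lemma 1.** Let $a\le b\le d+1$, and let $\psi:S^a\to R^b$ be linear with $x_j\psi(x_iu)=x_i\psi(x_ju)$ for all $i,j$ and all $u\in S^{a-1}$. Then $\psi$ is multiplication by an element of $R^{b-a}$.

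*Proof.* The case $a=0$ is trivial. Otherwise, Koszul exactness gives a unique linear map $\psi':S^{a-1}\to R^{b-1}$ with $\psi(x_iu)=x_i\psi'(u)$. It satisfies the same hypothesis, since $x_j\psi'(x_iu)=\psi(x_ix_ju)$. Use induction on $a$. ∎

For a vector space $F$, call a $w$-dimensional subspace $P\subset\mathrm{Hom}(F,R^d)$ *admissible* if:

- **(A1)** $p(v)p'(v')=p(v')p'(v)$ in $R^{2d}$ for all $p,p'\in P$ and $v,v'\in F$;
- **(A2)** the span $R^dP\subset\mathrm{Hom}(F,R^{2d})$ has dimension at most $r_{2d-1}$.

Fix $E=\mathbb C^N$. For $W\subset\mathrm{Hom}(E,R^d)$ and $F\subset E$, let $W|_F$ and $W_F$ be the image and kernel of restriction to $F$. Put $\rho(F)=\dim W|_F$ and $W(v)=\{p(v):p\in W\}$. A *candidate for $f$* is an admissible $W\subset\mathrm{Hom}(E,R^d)$ such that:

- **(C1)** $\rho(F)\ge (w/N)\dim F$ for every subspace $F\subset E$;
- **(C2)** if $d\ge4$, then for every plane $F\subset E$, the space $W|_F$ lies in an admissible subspace of $\mathrm{Hom}(F,R^d)$.

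Condition (C1) is semistability for the action of $\mathrm{SL}(E)$ on the Grassmannian. Strict inequality for all $0\ne F\ne E$ is stability [Si, Proposition 1.14].

For an isomorphism $\ell:E\to R^1$, call the subspace $\ell R^{d-1}=\{v\mapsto\ell(v)u:\ u\in R^{d-1}\}$ *standard*.

**Lemma 2.** Standard subspaces are stable candidates.

*Proof.* Conditions (A1) and (A2) are clear. Let $\dim F=j\ge1$. The annihilator of $\ell(F)$ in $R^{d-1}$ is dual to $(R/\ell(F)R)^{\sigma-d+1}$. The ring $R/\ell(F)R$ is a quotient of a complete intersection in $N-j$ variables with socle degree $\sigma-j(d-2)$. So $w-\rho(F)$ is at most the dimension of this complete intersection in degree $d-1-j(d-2)$.

That dimension is zero if $j\ge3$, or if $j=2$ and $d\ge4$. In the other cases it is at most $N-1<w(N-2)/N$. This gives stability and (C2). ∎

**Lemma 3.** The subscheme of $\mathrm{Gr}(w,\mathrm{Hom}(E,R^d))$ defined by (A1) has tangent space of dimension at most $N^2-1$ at a standard point.

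*Proof.* Choose a basis of $E$ with $\ell=x$. Represent a tangent vector by a linear map $\phi:R^{d-1}\to\mathbb C^N\otimes R^d$, and put $\psi(u)=x\wedge\phi(u)$. Linearizing (A1) gives $u\psi(u')=u'\psi(u)$.

For $u\in R^{d-2}$, it follows that $x_j\psi(x_iu)-x_i\psi(x_ju)$ annihilates $R^{d-1}$. It therefore vanishes, as $2d+1\le\sigma$. By Lemma 1, $\psi(u)=u\theta$ with $\theta\in\Lambda^2\mathbb C^N\otimes R^2$.

Now $x\wedge\theta$ annihilates $R^{d-1}$, so it is zero. By Koszul exactness, $\theta=x\wedge\lambda$ with $\lambda\in\mathbb C^N\otimes R^1$, and then $\phi(u)-u\lambda\in xR^{d-1}$. So every tangent vector comes from $(\mathbb C^N\otimes R^1)/\mathbb Cx$. ∎

Let $f_0=\sum x_i^d$. The ring $R_{f_0}=S/(x_1^{d-1},\dots,x_N^{d-1})$ is $\mathbb Z^N$-graded. A $\mathbb Q^N$-grading of $E$ induces one on $\mathrm{Hom}(E,R_{f_0})$. A map of weight $\beta$ sends $E_\alpha$ into $\mathbb Cx^{\alpha+\beta}$, which is read as zero unless $x^{\alpha+\beta}$ is a nonzero monomial of $R_{f_0}$.

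**Proposition 4.** A candidate for $f_0$ that is homogeneous for some $\mathbb Q^N$-grading of $E$ is standard.

We prove this in §§3–5.

*Proof of Theorem A.* Let $\mathcal Z$ be the set of pairs $(f,W)$ with $W$ a candidate for $f$, inside the Grassmann bundle over $B$. Admissibility is a closed condition. So is (C2): the condition for one plane is closed in $(f,W,F)$ by properness, and the projection forgetting $F$ is open. Thus $\mathcal Z$ is the semistable locus of a variety projective over $B$, and $\mathcal Z/\!/\mathrm{SL}(E)$ is projective over $B$.

The standard pairs form a subset $\mathcal S$ with one stable orbit over each $f$. It is the preimage of a section of $\mathcal Z/\!/\mathrm{SL}(E)\to B$, so it is closed in $\mathcal Z$. It is irreducible of dimension $\dim B+N^2-1$. By Lemma 3, the tangent space of $\mathcal Z$ at a point of $\mathcal S$ has at most this dimension, so $\mathcal S$ is also open. Hence $\mathcal Z'=\mathcal Z\setminus\mathcal S$ has a quotient projective over $B$, and its image in $B$ is closed. Let $U$ be the complement of this image.

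Suppose $f_0\notin U$. The torus $T=(\mathbb C^*)^N$ acts on $R_{f_0}$ by ring automorphisms. So it acts on the nonempty projective variety $\mathcal Z'_{f_0}/\!/\mathrm{SL}(E)$, where it has a fixed point. Take $W$ in the closed orbit above that point. The stabilizer of $W$ in $\mathrm{SL}(E)\times T$ surjects onto $T$, so it contains a torus mapping isogenously onto $T$. This torus defines a $\mathbb Q^N$-grading of $E$ for which $W$ is homogeneous. That contradicts Proposition 4, so $f_0\in U$.

Now let $f,g,\varphi$ be as in the theorem. By duality, the kernel of the surjection $\mathrm{Sym}^2R_f^d\to R_f^{2d}$ consists of the tensors whose contraction with $\mathbf y_f$ is zero. So $\varphi$ identifies the multiplications $R^d\times R^d\to R^{2d}$ of $g$ and $f$. It therefore carries a standard subspace for $g$ to a candidate for $f$, which is standard since $f\in U$.

After a linear change of variables in $g$, we get a linear map $\psi:R_g^{d-1}\to R_f^{d-1}$ with $\varphi(x_iu)=x_i\psi(u)$. Apply Lemma 1 to its composite with $S^{d-1}\to R_g^{d-1}$. It shows that $\varphi$ is induced by a nonzero multiple of the identity of $S^d$, which is itself induced by rescaling the variables. In particular $J_g^d=J_f^d$.

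We finish with the usual Mather–Yau argument. Every smooth member $f_t$ of the pencil $(1-t)f+tg$ has $J^d_{f_t}=J_f^d$, since the first space lies in the second and both have dimension $N^2$. So $\mathfrak{gl}_N\to J_f^d$, $\xi\mapsto\xi\cdot f_t$, is an isomorphism. Along a path of smooth members from $f$ to $g$ we can thus write $\dot f_t=\xi_t\cdot f_t$. Integrating shows that $g\in\mathrm{GL}_N\cdot f$. ∎

## 3. Combinatorial tools

In §§3–5, $R=R_{f_0}$, $e=d-2$, and $W$ is a homogeneous candidate. Let $M_k$ be the set of monomials of degree $k$ with all exponents at most $e$. We list it lexicographically, starting with the highest power of $x_1$.

For $X\subset M_i$, let $X^{\rm lex}$ be the initial segment of the same size. For $i\le k\le\sigma$, let $\partial_kX$ be the set of multiples of elements of $X$ in $M_k$. Write $\partial=\partial_{2d}$. We use three classical results.

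- **Clements–Lindström** [CL]: $\partial_k(X^{\rm lex})$ is an initial segment, and $|\partial_k(X^{\rm lex})|\le|\partial_kX|$.
- **Normalized matching** [An, Chapter 4]: $|\partial_kX|/|M_k|\ge|X|/|M_i|$, in any number of variables.
- **Kruskal–Katona, in Lovász's form** [Lo, Problem 13.31]: a graph with $\binom y2$ edges, where $y\ge5$ is real, has at most $\binom y5$ five-cliques.

For $i+j\le\sigma$, put $\nu_j(X)=\{u\in M_j:uX\ne0\}$. Then $u\in\nu_j(X)$ exactly when $(x_1\cdots x_N)^e/u\in\partial_{\sigma-j}X$. Hence $\nu_j(X^{\rm lex})$ is a final segment, and
$$|\nu_j(X^{\rm lex})|\le|\nu_j(X)|,\qquad XY=0\ \Rightarrow\ X^{\rm lex}Y^{\rm lex}=0. \tag{1}$$

Let $\epsilon_1,\dots,\epsilon_N$ be the standard basis of $\mathbb Q^N$. A *root* is a vector $\epsilon_i-\epsilon_j$ with $i\ne j$.

**Lemma 5.** If all pairwise differences of $\alpha_1,\dots,\alpha_N\in\mathbb Q^N$ are roots, then after translation and reordering, either $\alpha_i=\epsilon_i$ for all $i$, or $\alpha_i=-\epsilon_i$ for all $i$.

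*Proof.* Translate so that $\alpha_1=0$. The others are $N-1$ distinct roots, any two of which share their positive index or their negative index. So all share one positive index, or all share one negative index. ∎

Translating the weights of $E$ does not affect homogeneity.

## 4. Proof of Proposition 4 for $d\ge4$

Put $c=\binom N2$ if $d\ge5$, and $c=\lceil w/N\rceil-1$ if $d=4$. Then
$$c<w/N,\qquad w-2c>r_{d-2}. \tag{2}$$
For $d=4$ this follows from $w=N(N-1)(N+4)/6$ and $N\ge8$. For $d\ge5$ we have
$$\frac wN-c\ge\frac{(N-1)(N^2-5N+18)}{24}>0,\qquad w-2c-r_{d-2}\ge\binom{N+2}4-N^2>0 .$$

**Lemma 6.** Let $X,Y\subset M_d$ satisfy $XY=0$, $|X|+|Y|=w$ and $|\partial X|+|\partial Y|\le r_{2d-1}$. Then $\min(|X|,|Y|)\le c$.

*Proof.* Suppose $c<|X|\le|Y|$. By Clements–Lindström and (1), we may assume that $X$ and $Y$ are initial segments.

**Case $d\ge5$.** The set $X$ contains the $c$ multiples of $x_1^e$, and also $x_1^{e-1}x_2^3$. Since $d+2\le(N-1)e$, every element of $Y$ is divisible by $x_1$. It is then divisible by $x_1^2$ or by $x_1x_2^{e-2}$. The number of multiples of $x_1^2$ in $M_d$ is $h=\binom{N+d-3}{d-2}-N$. Thus
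$$|Y|\le h+\binom{N+1}3-1 .$$

Since $N\ge d$, we have $w-h=\binom{N+d-3}{d-1}>h$. So $Y$ contains all multiples of $x_1^2$, and also $x_1x_2^ex_3$. Every element of $X$ is therefore divisible by $x_1^e$, by $x_1^{e-1}x_2$, or by $x_1^{e-1}x_3^e$. This gives $|X|\le2c+1$. Adding the two bounds,
$$\binom{N+2}4\le w-h\le N(N-1)+\binom{N+1}3 ,$$
which is false for $N\ge6$.

If $d=N=5$, then $w=65$, $h=30$ and $|Y|\le49$. So $|X|\ge16$, and $X$ contains $x_1^2x_2^2x_3$ and $x_1^2x_2^2x_4$. Every element of $Y$ is then divisible by $x_1^2$ or by $x_1x_2^2$. Hence $|X|+|Y|\le21+39<65$, a contradiction.

**Case $d=4$.** We first show $|X|\le\binom N2$. Since $|Y|\ge w/2\ge2\binom N2$, we have $x_1x_3^2x_4\in Y$. So $x_1x_2^2x_4\notin X$, which means $|X|\le\binom N2+1$. Then $|Y|\ge3\binom N2-1$, so $x_1x_3x_4^2\in Y$. Hence $x_1x_2^2x_3\notin X$, as required.

Put $n=N-2$, and let $t_j$ be the number of elements of $M_j$ in the variables $x_3,\dots,x_N$. Write $|X|=N-1+k$. The bounds $w/N\le|X|\le\binom N2$ become $t_2/3\le k\le t_2$.

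The set $X$ consists of the multiples of $x_1^2x_2$, together with $x_1^2X'$, where $X'$ is the set of the first $k$ quadratic monomials in $x_3,\dots,x_N$. The set $Y$ consists of all multiples of $x_1$ except $x_1Y'$, where $Y'$ is the set of the last $k$ cubic monomials in $x_3,\dots,x_N$.

In these $n$ variables, let $G$ count the elements of $M_6$ with a divisor in $X'$. Let $L$ count the elements of $M_7$ all of whose cubic divisors lie in $Y'$. Then
$$|\partial X|=t_5+t_4+G,\qquad|\partial Y|=r_7-t_5-t_4-t_3-L .$$
It suffices to prove $G-L>t_3$, since this contradicts the hypothesis.

If $N=8$, then $7\le k\le21$. So $X'$ contains all quadratic multiples of $x_3$, and $Y'$ does not involve $x_3$. Hence $G\ge141-45=96$ and $L\le30$, while $t_3=50$.

If $N\ge12$, then $n\ge10$. We have $t_2=n(n+1)/2$, $t_3=n(n-1)(n+4)/6$, and
$$t_6=\frac{n(n-1)(n-2)(n^3+18n^2+17n-120)}{720},$$
$$t_7=\frac{n(n-1)(n-2)(n-3)(n^3+27n^2+116n-120)}{5040}.$$
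For $n\ge10$, the cubic factor in $t_7$ is at most $7/4$ times the cubic factor in $t_6$. This gives $t_2t_7<\frac34t_3t_6$. The formulas also give $t_6>12t_3$. By normalized matching,
$$G-L\ge k\Big(\frac{t_6}{t_2}-\frac{t_7}{t_3}\Big)>\frac{k\,t_6}{4t_2}\ge\frac{t_6}{12}>t_3 .\qquad∎$$

**Lemma 7.** Let $v_1,v_2\in E$ be independent homogeneous vectors of weights $\alpha_1,\alpha_2$. Then $x^{\alpha_1-\alpha_2}=y/z$ for two distinct variables $y,z$. Moreover, there is $\kappa\in\mathbb C^*$ with $\kappa z\,p(v_1)=y\,p(v_2)$ for all $p\in W$.

*Proof.* Let $F=\langle v_1,v_2\rangle$. By (C2), the admissible subspaces containing $W|_F$ form a nonempty projective variety. By Borel's theorem, one of them, $P$, is homogeneous. By (C1) and (2), $\dim P(v)>c$ for every nonzero $v\in F$.

Write elements of $P$ as pairs $(p(v_1),p(v_2))$. There is a homogeneous basis of $P$ whose elements have the forms $(a,0)$, $(a,\kappa b)$ and $(0,b)$, with $a,b\in M_d$ and $\kappa\in\mathbb C^*$. In a two-dimensional weight space we choose $(a,0)$ and $(0,b)$. Give these elements the *slopes* $0,\kappa,\infty$, and let $P_\kappa$ be the set of basis elements of slope $\kappa$.

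Order the slopes with $0$ first and $\infty$ last, and cut this list anywhere. Let $X$ be the set of first monomials $a$ before the cut, and $Y$ the set of second monomials $b$ after it. Then $|X|+|Y|=w$. Applying (A1) to two elements of different slopes gives $XY=0$.

We also have $|\partial X|+|\partial Y|\le\dim R^dP\le r_{2d-1}$. Indeed, each element of $\partial X$ or $\partial Y$ gives a nonzero homogeneous vector of $R^dP$. At most two of these vectors share a weight, and two that do have different slopes.

By Lemma 6, every cut has at most $c$ basis elements on one side. Since $\dim P(v_i)>c$, we have $|P_0|,|P_\infty|<w-c$, and hence $|P_0|,|P_\infty|\le c$. The partial sums of the class sizes must therefore jump from at most $c$ to at least $w-c$ at some $\kappa\in\mathbb C^*$. For this slope,
$$|P_\kappa|\ge w-2c .$$

If $\alpha_1=\alpha_2$, replace $v_2$ by $v_2-\kappa v_1$. Then $|P_0|\ge w-2c>c$, a contradiction. So $x^{\alpha_1-\alpha_2}=y/z$ with coprime monomials $y,z$ of a common degree $j\ge1$. The elements of $P_\kappa$ have the form $(yu,\kappa zu)$ with $u\in M_{d-j}$. By (2), $j=1$.

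Put $Z=\{u\in M_{d-1}:(yu,\kappa zu)\in P\}$ and $\delta(p)=\kappa z\,p(v_1)-y\,p(v_2)$. The space $\delta(P)$ is spanned by a set $D\subset M_{d+1}$, and we must show that $D$ is empty. By (A1), $DZ=0$, so
$$|\nu_{d-1}(D)|\le w-|Z|\le2c. \tag{3}$$

Suppose $D\ne\emptyset$, and apply (1). If $d=4$, then $D^{\rm lex}$ contains $x_1^2x_2^2x_3$. Counting cubics in $x_4,\dots,x_N$ gives
$$|\nu_3(D)|\ge(N-3)(N-4)(N+1)/6\ge2w/N>2c .$$
If $d\ge5$, then $D^{\rm lex}$ contains $x_1^ex_2^3$. Counting monomials in $x_3,\dots,x_N$ gives
$$|\nu_{d-1}(D)|\ge\binom{N+d-4}{d-1}-(N-2).$$
This exceeds $2c=N(N-1)$ when $N\ge d\ge6$, and when $d=5$, $N\ge10$. So (3) fails unless $d=N=5$.

In that case $|\nu_4(D)|\ge12$. If $|D|\ge2$, then $D^{\rm lex}$ also contains $x_1^3x_2^2x_3$, and $|\nu_4(D)|\ge21>2c$. So $|D|=1$, and $\ker\delta\subset P$ has dimension $64$. It is spanned by elements $(yu,\kappa zu)$ with $u\in Z$, and by some of the twelve elements $(z^3q,0)$, $(0,y^3q)$, where $q$ is a quadratic monomial in the other three variables. For each of the three squarefree $q$, (A1) allows at most one of the two elements. Hence $|Z|\ge55$, and (3) gives $12\le10$, a contradiction. ∎

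Now take a homogeneous basis $v_1,\dots,v_N$ of $E$, and write $p_i=p(v_i)$. By Lemmas 5 and 7, there are two cases.

**The weights are $-\epsilon_i$.** Then $\kappa_{ij}x_ip_i=x_jp_j$ on $W$. So a monomial $a\in W(v_1)$ is either divisible by $x_1^e$, or has $x_1a$ divisible by $x_1\cdots x_N$. The second option requires $N=d$ and accounts for at most $N$ monomials.

Thus at most $2N-3$ monomials of $W(v_1)$, or $3N-3$ if $N=d$, are not of the form $x_1^ex_ix_j$ with $3\le i<j$. But $\dim W(v_1)\ge w/N$, which exceeds $2N-3$ for $d=4$ and exceeds $3N-3$ for $d\ge5$. So some homogeneous $p\in W$ has $p_1=x_1^ex_ix_j$ with $3\le i<j$. Its weight forces $p_2=0$.

Likewise, some $p'\in W$ has $p'_2=x_2^ex_kx_l$ with $3\le k<l$. As $e\ge2$, we get $p_1p_2'-p_2p_1'\ne0$. This contradicts (A1).

**The weights are $\epsilon_i$.** Then $\kappa_{ij}x_jp_i=x_ip_j$ on $W$. Let $p\in W$ be nonzero of weight $\beta$. If $\beta_i<0$, then $p_i$ is the only nonzero entry, and $x_jp_i=0$ for all $j\ne i$. This is impossible, as $(N-1)e>d$.

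So $p=(c_ix_iu)_i$ with $u=x^\beta\in M_{d-1}$. If $i\ne j$ and $x_iu$, $x_ju$ are nonzero, then $x_ix_ju\ne0$, so $c_j=\kappa_{ij}c_i$. Hence each weight space has dimension at most one. Since $\dim W=w$, every $u\in M_{d-1}$ occurs.

For $u=x_1\cdots x_{d-1}$ all entries are nonzero. Rescale the $v_i$ so that all $c_i=1$ for this $u$. Then all $\kappa_{ij}=1$, and $W$ is standard. ∎

## 5. Proof of Proposition 4 for $d=3$

Now $N=9$ or $N\ge12$. Monomials are subsets of $\{1,\dots,N\}$, and $w=\binom N2$, $r_5=\binom N5$. Put
$$A=\binom{N-1}5,\qquad A'=\binom{N-2}5,\qquad b=\binom{N-1}2-9 .$$
Note that $w-b=N+8<b$.

Let $s(n)$ be the minimum of $|\partial X|$ over sets $X$ of $n$ triples. It is attained by the initial segment, so $s(1)=\binom{N-3}3$ and $s(b)=A$.

**Lemma 8.**

(i) If integers $0\le n_i<b$ satisfy $\sum n_i=w$ and $\sum s(n_i)\le\binom N5$, then $N=9$ and the nonzero $n_i$ are $18,18$.

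(ii) $2s(\lceil b/2\rceil)+A-A'>\binom N5$.

*Proof.* For $N=9$ we have $b=19$, $A=56$, $A'=21$, $\binom95=126$, and:

| $n$ | 1 | 2 | 3 | 4–7 | 8 | 9 | 10–13 | 14 | 15–18 |
|---|---|---|---|---|---|---|---|---|---|
| $s(n)$ | 20 | 30 | 34 | 35 | 45 | 49 | 50 | 54 | 55 |

This gives (ii). Also $s(n)\ge18+2n$ for $1\le n\le18$, with equality only at $n=1$. So three or more nonzero parts give a sum above $126$, which proves (i).

Let $N\ge12$. For real $0\le n\le b-1$, define $y\in[5,N-1]$ by $\binom y2=\binom{N-1}2-n$, and put $\lambda(n)=A-\binom y5$. Apply Lovász's bound to the graph of pairs $\{i,j\}\not\ni1$ with $x_1x_ix_j$ outside the initial segment. It gives $s(n)\ge\lambda(n)$.

We have $\lambda(0)=0$. The function $\lambda$ is increasing and concave, because $\big(\frac{d}{dy}\binom y5\big)/(y-\frac12)$ is positive and increasing for $y\ge5$. Also
$$\lambda(b-1)=A-1,\qquad\lambda(N-2)=\tbinom{N-2}4,\qquad\lambda(2N-5)=\tbinom{N-2}4+\tbinom{N-3}4 .$$
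Since $w=(b-1)+(N+9)$ and $N+7\le2N-5$, concavity gives
$$\sum s(n_i)\ge\lambda(b-1)+\lambda(N+7)\ge A-1+\tbinom{N-2}4+\tfrac94\tbinom{N-4}3 .$$
On the other hand, $\binom N5=A+\binom{N-2}4+\binom{N-2}3$. The inequality $\frac94\binom{N-4}3>\binom{N-2}3+1$ reads $126>121$ at $N=12$, and it persists for larger $N$. This proves (i).

For $n=\lceil b/2\rceil$ we have $\binom y2\le\frac35\binom{N-1}2$. The ratios $(y-i)/(N-1-i)$ decrease with $i$, so $\binom y5\le(\frac35)^2A$. Therefore
$$2s(n)\ge\frac{32}{25}A>\Big(1+\frac{20}{(N-1)(N-5)}\Big)A=\binom N5-A+A'.\qquad∎$$

For a space $V$ of linear maps into $R^3$, put $\tau(V)=\dim R^3V$. Restriction to a subspace $F$ gives
$$\tau(V)\ge\tau(V|_F)+\tau(V_F).\tag{4}$$
Suppose $V$ is homogeneous, and take a complete flag $(F_i)$ of homogeneous subspaces of its source. Its *increments* are $n_i=\dim V|_{F_i}-\dim V|_{F_{i-1}}$. By (4), $\tau(V)\ge\sum s(n_i)$. Recall that $\tau(W)\le\binom N5$.

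We also use the following **overlap bound**. For weights $\alpha\ne\alpha'$, at most $A'$ weights $\gamma$ have both $x^{\gamma+\alpha}$ and $x^{\gamma+\alpha'}$ in $M_6$, and equality forces $\alpha-\alpha'$ to be a root. Indeed, if such a $\gamma$ exists, then $x^{\alpha-\alpha'}$ is a quotient of disjoint monomials of some degree $j\ge1$, and the count is $\binom{N-2j}{6-j}$.

**Step 1. Every homogeneous complete flag of $E$ has an increment $\ge b$ for $W$.**

Otherwise, by Lemma 8(i), $N=9$ and some homogeneous $F$ has $\rho(F)=18$. Choose such an $F$ maximal. By (C1), $\dim F\le4$.

Every homogeneous complete flag through $F$ has nonzero increments $18,18$. Hence $\tau(W|_F)\ge55$. By maximality, evaluation at any nonzero homogeneous $v\in E/F$ is injective on $W_F$.

Two independent such vectors have different weights, since otherwise some combination of them is killed by a nonzero homogeneous element of $W_F$. The overlap bound gives $\tau(W_F)\ge55+55-21$. Then $\tau(W)\ge144>126$, a contradiction.

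**Step 2. Choice of a subspace $F$.**

Choose $F$ maximal among homogeneous subspaces with $\rho(F)<b$. Let $v\notin F$ be homogeneous, and consider a homogeneous complete flag through $F\subset F+\mathbb Cv$. The earlier increments sum to less than $b$. The later ones sum to at most $w-b<b$. By Step 1,
$$\dim W_F(v)\ge b\quad\text{for every nonzero homogeneous }v\in E/F.\tag{5}$$
Thus $\rho(F)\le N+8$, and (C1) gives $\dim F\le4$. Put $k=\dim E/F\ge N-4$.

**Step 3. The weight spaces of $E/F$ have dimension at most one.**

Suppose first that $E/F$ has a single weight. Then $W_F=\bigoplus_{a\in M_3}V_a\otimes a$ with $V_a\subset(E/F)^*$. By (5), the $V_a$ span $(E/F)^*$. Choose a basis from their union. The flag given by the dual basis has all $k$ increments nonzero, and the first is at least $b$. So
$$\tau(W_F)\ge A+(N-5)\binom{N-3}3>A+\binom{N-1}4=\binom N5 ,$$
a contradiction.

In the remaining case, suppose $E/F$ contains a plane $H$ of weight $\alpha$ and a nonzero vector $v$ of a different weight. Write $W_F|_H=\bigoplus V_a\otimes a$ with $V_a\subset H^*$. Let $C_0=\{a:V_a=H^*\}$. Group the $a$ with $\dim V_a=1$ according to the line $V_a$, into classes $C_1,C_2,\dots$ of nonincreasing size.

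Apply (5) to a vector killed by the line of $C_1$, or to any nonzero vector of $H$ if there are no such classes. This gives $|C_0|+\sum_{i\ge2}|C_i|\ge b$. Hence both
$$X=C_0\cup C_1\cup C_3\cup\cdots\quad\text{and}\quad Y=C_0\cup C_2\cup C_4\cup\cdots$$
have at least $b/2$ elements.

For $a\in X$ and $a'\in Y$ we have $V_a+V_{a'}=H^*$. So the weights $\gamma$ with $x^{\gamma+\alpha}\in M_6$ contribute at least $|\partial X|+|\partial Y|$ to $\tau(W_F)$. By (5) and the overlap bound, evaluation at $v$ detects at least $A-A'$ further weights. This contradicts Lemma 8(ii).

**Step 4. $F=0$.**

Let $v_1,\dots,v_k$ be a homogeneous basis of $E/F$, with distinct weights $\alpha_i$. By (5), we can choose a set $\Gamma_i$ of exactly $A$ weights of $R^3W_F$ on which evaluation at $v_i$ is nonzero. Since $|\Gamma_i\cap\Gamma_j|\le A'$ for $i\ne j$, Cauchy–Schwarz gives
$$\tau(W_F)\ge\Big|\bigcup\Gamma_i\Big|\ge\frac{(kA)^2}{kA+k(k-1)A'}=\binom N5-\binom{N-1}4\frac{N-k}{k(N-6)+5}.\tag{6}$$
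As $k\ge N-4$, the subtracted term is less than $\binom{N-1}3/(N-6)\le\binom{N-3}3=s(1)$. If $F\ne0$, then $\tau(W|_F)\ge s(1)$ by (C1), and (4) gives $\tau(W)>\binom N5$. So $F=0$ and $k=N$.

**Step 5. The equality case.**

Equality now holds throughout (6). So all differences $\alpha_i-\alpha_j$ are roots. Also, $R^3W$ has exactly $\binom N5$ weights, each of multiplicity one, and each lies in exactly $N-5$ of the sets $\Gamma_i$. Apply Lemma 5.

If $\alpha_i=-\epsilon_i$, every weight $\gamma$ has $x^{\gamma-\epsilon_i}\in M_6$ for at least two values of $i$. So $\gamma$ is a 7-set. Then no monomial of $R^3W(v_1)$ is divisible by $x_1$, which is absurd.

Hence $\alpha_i=\epsilon_i$. The same reasoning shows that the weights of $R^3W$ are exactly the 5-sets $\gamma$. The generator of weight $\gamma$ is nonzero on every $v_i$ with $i\notin\gamma$. All monomials of $R^3W(v_i)$, and hence all those of $W(v_i)$, are divisible by $x_i$. So the weights of $W$ are 2-sets.

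Let $(c_ix_ix^\beta)_i\in W$ be nonzero, and let $i,j\notin\beta$. Choose a 5-set $\gamma\supset\beta$ avoiding $i$ and $j$. Multiplying by $x^{\gamma-\beta}$ shows that $(c_i,c_j)$ is a multiple of the corresponding pair of nonzero coefficients in weight $\gamma$. So all $c_i$ with $i\notin\beta$ are nonzero, and the weight $\beta$ has multiplicity one. Since $\dim W=\binom N2$, every 2-set occurs.

Any two 2-sets avoiding $i,j$ lie in a common 5-set avoiding $i,j$. So $\kappa_{ij}=c_j/c_i$ does not depend on $\beta$. Choosing $\beta$ to avoid $i,j,l$ gives $\kappa_{ij}\kappa_{jl}=\kappa_{il}$. After rescaling the $v_i$, all $\kappa_{ij}=1$, and $W$ is standard. ∎

This completes the proofs of Proposition 4 and Theorem A.

## 6. Proof of Theorem B

We follow the standard passage from variational to generic Torelli [D; V3, §1.1].

Griffiths' residue map identifies $H^{N-2-q,q}_{\rm prim}(X_f)$ with $R_f^{(q+1)d-N}$. After rescaling these identifications, the derivative of the Hodge filtration in a direction $h\in S^d$ is multiplication by $h$ [CaG]. Since $d\mid N$, the sum of the Hodge pieces is $R_f^{(d)}=\bigoplus_kR_f^{kd}$. So the graded algebra of operators generated by these derivatives is $R_f^{(d)}$.

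Consider the triples $(f,g,\gamma)$, where $\gamma$ is a morphism of integral Hodge structures between the primitive cohomology groups of $X_f$ and $X_g$. By Cattani–Deligne–Kaplan [CDK, Theorem 1.1], the triples with $\gamma$ of bounded norm form an algebraic variety finite over $B\times B$. Stratify these countably many varieties into smooth pieces. By generic smoothness, the critical values of the first projection on each piece lie in a proper closed subset of $B$. Take $f\in U$ outside all these subsets.

Let $\gamma$ be an isomorphism of rational Hodge structures, scaled to be integral. The first projection has a local holomorphic section through $(f,g,\gamma)$. So $\gamma$ identifies the variation of Hodge structure near $f$ with a pullback of the variation near $g$.

Differentiating, we see that conjugation by $\gamma$ embeds $R_f^{(d)}$ into $R_g^{(d)}$ as a graded algebra. The dimensions agree, so this is an isomorphism. Its degree-$d$ part identifies $\mathbf y_f$ with a multiple of $\mathbf y_g$, and Theorem A applies.

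Isometries of the integral lattices all have the same norm. For them only finitely many pieces occur, so the set of permitted $f$ is Zariski open and dense. ∎
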